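\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Optimal confluence and absence of five-stars]{Geodesics in the Brownian map:\\ Optimal confluence and absence of five-stars}
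\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain the sharp forms of two theorems of Miller and Qian which concern all geodesics of the Brownian map simultaneously.

First, we show that two geodesics at Hausdorff distance at most $\eps$ agree except within distance $C\eps\log\eps^{-1}$ of their endpoints, and that this order of magnitude cannot be improved. The previous bound was $\eps^{1-o(1)}$.

Second, we show that no point of the Brownian map is the starting point of five otherwise disjoint geodesics. The maximal number of arms of a geodesic star is therefore four. This settles the critical case left open by Miermont, by Miller and Qian, and by Le Gall.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\parindent 0pt
\setlength{\parskip}{0.18cm plus1mm minus1mm}

\section{Introduction}

\subsection{Background and overview}

The Brownian map $(\CS,d,\nu)$ is the scaling limit of large uniform planar quadrangulations \cite{LG13,Mie}. It is a geodesic metric measure space, homeomorphic to the sphere and of Hausdorff dimension $4$. Le Gall \cite{LG10} described the geodesics which end at a $\nu$-typical point, and proved that any two of them merge before they reach it. Angel, Kolesnik and Miermont \cite{AKM} studied certain networks of geodesics between exceptional points.

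Miller and Qian \cite{MQ} obtained results valid for all geodesics at once. Their main theorem is \emph{strong confluence}: for each $u>0$ and all small $\eps$, two geodesics at Hausdorff distance at most $\eps$ coincide except within distance $\eps^{1-u}$ of their endpoints \cite[Theorem~1.1]{MQ}. Under the additional hypothesis that one geodesic stays close to a fixed side of the other, they replace $\eps^{1-u}$ by $C\eps\log\eps^{-1}$ \cite[Theorem~1.2]{MQ}, and they predict that this order is optimal. Strong confluence has since been extended to Liouville quantum gravity (LQG) by Bhatia and Kavvadias \cite{BK}.

One application concerns geodesic stars. A point $z$ is a \emph{$k$-star} if there are $k$ geodesics from $z$ which are disjoint except at $z$. Let $\Psi_k$ be the set of $k$-stars. Miermont \cite{Mie} predicted that $k$-stars exist for $k\le4$ and not for $k\ge6$. Miller and Qian proved that $\Psi_6=\emptyset$ and that $\dim_{\mathrm H}\Psi_k\le5-k$ for $k\le 5$ \cite[Theorem~1.4]{MQ}. Le Gall \cite{LG22} proved the matching lower bounds for $k\le4$. The case $k=5$ is critical, and is posed as an open problem in \cite{MQ} and \cite{LG22}. See also the work of Mourichoux \cite{Mou}, which rules out three-armed stars in which any two arms form a geodesic. Exponents alone cannot decide the question, since other exceptional sets of dimension zero in the Brownian map, such as the pairs of points joined by nine geodesics, are non-empty \cite{AKM}.

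We state our results under the infinite measure $\mu=\mu_{\mathrm{BM}}$ on Brownian maps with free area. By scaling, they also hold for the map of unit area.

\subsection{The optimal rate of confluence}

\begin{theorem}\label{thm:confluence}
There are constants $0<c<C<\infty$ such that, for $\mu$-a.e.\ instance of $(\CS,d,\nu)$, the following statements hold for all sufficiently small $\eps>0$.
\begin{enumerate}[(i)]
\item Let $\delta=C\eps\log\eps^{-1}$. If $\eta_i\colon[0,T_i]\to\CS$, $i=1,2$, are geodesics with $T_i\ge2\delta$ whose ranges are at Hausdorff distance at most $\eps$, then $\eta_i([\delta,T_i-\delta])\subseteq\eta_{3-i}$ for $i=1,2$.
\item There exist two disjoint geodesics of length at least $c\eps\log\eps^{-1}$ whose ranges are at Hausdorff distance at most $\eps$.
\end{enumerate}
\end{theorem}

Part (i) removes the one-sidedness hypothesis from \cite[Theorem~1.2]{MQ}. The geodesics in (ii) are the two sides of a geodesic slice, and they are close to each other inside this slice. They thus remain close when the sphere is cut open along one of them, so the order $\eps\log\eps^{-1}$ is optimal in the one-sided setting too. We do not determine the best constants.

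\subsection{Geodesic stars}

\begin{theorem}\label{thm:stars}
For $\mu$-a.e.\ instance of $(\CS,d,\nu)$ we have $\Psi_5=\emptyset$.
\end{theorem}

Together with \cite{LG22}, this shows that $k$-stars exist if and only if $k\le4$.

\subsection{Outline}

Section~\ref{sec:prelim} collects the results that we quote. In Section~\ref{sec:scales} we introduce a norm which allows us to multiply estimates over concentric metric bands, at the cost of a constant for each band.

In Section~\ref{sec:confluence} we prove Theorem~\ref{thm:confluence}. The main point is that a fixed fraction of every geodesic runs extremely close to a geodesic between two points of a random net of polynomial size. Along the latter, as with the X-shaped configurations of \cite[Section~3]{MQ}, there are many points which all nearby geodesics must visit.

Theorem~\ref{thm:stars} is proved by comparing two estimates on the area of the set of points which are $5$-stars at resolution $\eps$. In Section~\ref{sec:arms} we show that the mean of this area is $O(\eps^4)$, whereas \cite[Section~6]{MQ} gives $\eps^{4+o(1)}$. As in that work, we compare the arms with geodesics to the root. In Section~\ref{sec:cone} we show that the map conditioned on five arms looks locally like five slit Brownian planes glued together, and that in this space each scale contributes a constant amount of further approximate $5$-stars. In Section~\ref{sec:end} we deduce that a single true $5$-star would make the area much larger than $\eps^4$, on average over scales. The two estimates are compatible only if there is no $5$-star.

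Comparing a bounded first moment with a divergent conditional count is a classical way of treating critical exceptional sets. See \cite{Per} for points of increase and \cite{GLLQ} for fractals of planar Brownian motion. The Poisson description of disjoint geodesics to the root, which we use throughout, is taken from \cite{LG22}.

\section{Preliminaries}\label{sec:prelim}

The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Brownian map review}

We follow \cite[Section~2]{LG22}. Let $\N_a$ be the Brownian snake excursion measure, viewed as a measure on labelled trees with root label $a$, and let $W_*$ be the minimal label. For $b<a$,
\begin{equation}\label{eq:min}
\N_a(W_*<b)=\tfrac32(a-b)^{-2}.
\end{equation}
The measure $\mu$ is the law of the doubly marked space $(\CS,d,\nu,x,y)$ built from the tree $\CT$ under $\N_0$. Here $y$ is the root of $\CT$ and $x$ is the point of minimal label. We write
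\[ \sigma=\nu(\CS),\qquad |w|=d(x,w), \]
and shift the labels so that the label of $w$ is $|w|$. Multiplying distances by $\lambda$ and areas by $\lambda^4$ transforms $\mu$ into $\lambda^2\mu$. The measure $\mu$ is invariant under resampling $x$ or $y$ from $\nu/\sigma$, and $\mu(\sigma>a)=ca^{-1/2}$.

The \emph{simple geodesic} from a contour time of $\CT$ follows the running minimum of the labels. By \cite{LG10}, every geodesic to $x$ is simple, the point $x$ is not a $2$-star, and the geodesic from $x$ to $y$ is unique. We denote the latter by $\gamma\colon[0,|y|]\to\CS$. We write $z_1,z_2,\ldots$ for independent samples from $\nu/\sigma$.

\begin{lemma}\label{lem:net}
On $\{\delta\le\sigma\le\delta^{-1}\}$, the following holds off an event whose measure decays faster than any power of $\delta$. For every geodesic $\eta\colon[0,T]\to\CS$ from $x$, there is $i\le\delta^{-7}$ such that $d(z_i,\eta(T))\le\delta$ and the geodesic from $x$ to $z_i$ contains $\eta([0,T-\delta])$. Moreover,
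\begin{equation}\label{eq:area}
\mu\big(\operatorname{diam}\CS\ge1,\ \sigma\notin[\delta,\delta^{-1}]\big)=O(\delta^{1/2}).
\end{equation}
\end{lemma}

\begin{proof}
For unit area, the $\alpha$-H\"older norm of the label process has all moments when $\alpha<1/4$. By scaling, this gives \eqref{eq:area}. Divide $[0,\sigma]$ into at most $2\delta^{-6}$ equal intervals of length at most $\delta^5$. Off an event as in the statement, the labels oscillate by at most $\delta/2$ on each interval, and each interval contains the contour time of some $z_i$ with $i\le\delta^{-7}$. The reversal of $\eta$ is the simple geodesic from some time, and we take $z_i$ in the same interval as that time.
\end{proof}

\subsection{Filled balls, forests and metric bands}

Let $h(w)$ be the supremum, over all paths from $w$ to $y$, of the minimum of $|\cdot|$ along the path. Then $h\le|\cdot|$, the function $h$ is $1$-Lipschitz, and it changes by at most $d(x,x')$ if $x$ is replaced by another point $x'$. For $r<|y|$, the set $H_r=\{h\le r\}$ is the filled metric ball of radius $r$. By the cactus bound \cite[Proposition~3.1]{LG10}, $h(w)$ is the minimal label on the branch of $\CT$ from $y$ to $w$. For fixed $r$ we have a.e.\ $\partial H_r=\{h=r\}$, and $|\cdot|=r$ on this set.

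Follow the branches of $\CT$ from $y$ until their label first equals $r$. The subtrees beyond these points form a \emph{forest} $\CF_r$. Its trees are attached to the circle $\partial H_r$, which we parametrize by boundary length. Let $Z_r$ be the total boundary length and set $U_r=Z_r/r^2$. The \emph{depth} of a tree is its root label minus its minimal label. To \emph{truncate at $r$} is to remove the trees of $\CF_r$, and $\CG_r$ is the $\sigma$-algebra generated by $\CT$ truncated at $r$. We use the following facts from \cite[Sections~2 and~3]{LG22} and \cite[Section~2.2]{MQ}; see also \cite{BM} for slices.

\begin{enumerate}
\item[(F1)] We have $\mu(|y|>r,\,Z_r\in dz)=cr^{-3}z^{-1/2}e^{-3z/(2r^2)}\,dz$. Given $Z_r=z$, the set $\CS\setminus H_r$ with its internal metric $d_r$ is a Brownian disk of perimeter $z$ marked by $y$. It is $\CG_r$-measurable. Given $\CG_r$, the forest $\CF_r$ has the following rotation invariant law $\HH_{r,z}$. It consists of a Poisson process of intensity $dt\otimes\N_r(\,\cdot\,;W_*>0)$ on the circle, and of one independent \emph{special} tree with law $\N_r(\,\cdot\mid W_*=0)$ at a uniform position.
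\item[(F2)] Fix $t>0$ and measure labels relative to that of $y$. Given the tree truncated $t$ units below the label of $y$, the forest at that level is, up to a shift of the labels, a Poisson process of intensity $ds\otimes\N_0$ on the boundary circle. This is the reverse metric exploration.
\item[(F3)] The simple geodesics from two points of the circle are disjoint down to depth $t$ if and only if both arcs between them carry a tree of depth larger than $t$.
\item[(F4)] Lengths of paths are determined locally by the labelled trees. In particular, $\CF_s$ truncated at $r$ determines the \emph{band} $\CB(r,s)=\{r<h<s\}$, together with its path lengths, its area measure, its boundary at level $s$, and the functions $|\cdot|$ and $h$. The trees on an arc determine a \emph{slice}, which is a length space bounded by the simple geodesics from the ends of the arc. Concatenating arcs amounts to gluing slices along their sides.
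\end{enumerate}

Let $p\in\partial H_r$ be $\CG_r$-measurable. By (F3), the arc of length $2\beta^2$ centered at $p$ has diameter at most $2\alpha$ unless it carries a tree of depth larger than $\alpha$. By (F1) and \eqref{eq:min}, the conditional probability of such a tree is at most $3\beta^2/\alpha^2+\min(1,2\beta^2/Z_r)$. Hence, uniformly in $r\ge1/2$,
\begin{equation}\label{eq:arc}
\mu(\text{this arc has diameter larger than }2\alpha)=O(\beta^2/\alpha^2+\beta).
\end{equation}

For a single tree under $\N_s$, and for $r<s$ and $a>0$, we have \cite[Section~2.2]{CL2}
\begin{equation}\label{eq:laplace}
\N_s\big[1-e^{-3Z_r/(2a^2)}\big]=\tfrac32(s-r+a)^{-2}.
\end{equation}
By (F2) and \eqref{eq:min}, the tree truncated at $r$ has the following densities with respect to its law under $\N_s$, where $0\le a<r$:
\begin{equation}\label{eq:density}
e^{-3Z_r/(2r^2)}\ \text{ under }\N_s(\,\cdot\,;W_*>0),\qquad
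Z_r\Big(\frac{s-a}{r-a}\Big)^3e^{-3Z_r/(2(r-a)^2)}\ \text{ under }\N_s(\,\cdot\mid W_*=a).
\end{equation}

\subsection{Results of Miller and Qian}

We will use the following statements. Those numbered (M1), (M2) and (M5) hold $\mu$-a.e.

\begin{enumerate}
\item[(M1)] Two interior points of a geodesic are joined by a unique geodesic \cite[Proposition~5.1]{MQ}.
\item[(M2)] If $\eta$ is a geodesic and $s<t<s'$ are interior times, then every geodesic whose endpoints are sufficiently close to $\eta(s)$ and $\eta(s')$ passes through $\eta(t)$ \cite[Theorem~1.7]{MQ}.
\item[(M3)] Call $q\in\partial H_r$ \emph{$\eps$-optimal} if $d_r(y,q)\le|y|-r+\eps$. Given $Z_r$, the probability that there are $k+1$ such points at mutual boundary distance at least $\beta^2\ge\eps^2$ is $O((\eps/\beta)^{k+o(1)})$, uniformly in $Z_r$ \cite[Lemma~4.7]{MQ}.
\item[(M4)] Fix $r>0$ and $u\in(0,1)$. Off an event whose measure decays faster than any power of $\eps$, all $q,q'\in\partial H_r$ with $d(q,q')\le\eps$ satisfy $d_r(q,q')\le\eps^u$ \cite[Lemma~4.13]{MQ}.
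\item[(M5)] For each $u>0$ and all small $\eps$, every ball of radius $\eps$ has area at least $\eps^{4+u}$ \cite[Lemma~2.2]{MQ}.
\end{enumerate}

\subsection{Brownian plane review}

The Brownian plane $(\CP,d,\nu,x)$ is the scale invariant version of the Brownian map. Here infinity plays the role of $y$. It is needed only in Section~\ref{sec:cone}.

\begin{enumerate}
\item[(P1)] It is coded by a labelled tree with an infinite spine. The labels on the spine form a nine-dimensional Bessel process $(B_t)$, and on each side the subtrees form a Poisson process of intensity $2\,dt\,\N_{B_t}(\,\cdot\,;W_*>0)$. The part of the tree up to the last visit of $B$ to $s$ has law $\N_s(\,\cdot\mid W_*=0)$, and the remaining labels have a positive infimum \cite[Sections~2 and~3]{CL2}. There is a unique geodesic ray $\gamma$ from $x$ \cite[Proposition~15]{CL1}.
\item[(P2)] Facts (F3) and (F4) hold, as does the description of $\CF_r$ given $\CG_r$ in (F1). Now $Z_r$ has a Gamma law; see \cite[Proposition~1.2]{CL2} and \cite[Theorem~31]{LR}.
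\item[(P3)] The coding of \cite{CL1} is invariant under re-rooting at a fixed contour time \cite[Section~5.2]{CL1}. Hence $\E\int F(\CP,x,u)\,\nu(du)=\E\int F(\CP,u,x)\,\nu(du)$ for $F\ge0$.
\end{enumerate}

The Brownian plane is also a $\sqrt{8/3}$-quantum cone with its LQG metric \cite{MS,GM}. For each $n$, the quantum cone has an embedding in which the field on the unit disk is a whole-plane Gaussian free field plus $n-\sqrt{8/3}\log|\cdot|$, and these disks exhaust the surface as $n\to\infty$ \cite[Section~4.3]{DMS}. We need two consequences.

\begin{enumerate}
\item[(P4)] For all $L,\eta>0$, with positive probability there is a map $\psi$ from $B(x,L)$ to the Euclidean disk of radius $L$, with $\psi(x)=0$, which has $\eta$-dense image and changes distances by at most $\eta$.

Indeed, by the support theorem of Contreras Hip and Gwynne \cite{CG}, the LQG metric of the free field is, with positive probability, as close as we like to the Euclidean metric on the unit disk. By local absolute continuity, such a map then exists for small balls around an open set of points of $\CP$. We conclude by (P3) and scaling.
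\item[(P5)] There is a random sequence of continuous functions $\phi_m\ge0$ on $\CP$ with two properties. First, for each $m$, multiplying lengths by $e^{\phi_m}$ and areas by $e^{4\phi_m}$ gives a space whose law is absolutely continuous with respect to that of $\CP$. Second, for every open set $O\not\ni x$, every compact $K\subset O$ and every $n$, some $\phi_m$ is supported in $O$ and exceeds $n$ on $K$.

Indeed, we can take a countable family of smooth bump functions in each of the above punctured disks, and apply Weyl scaling \cite{GM} and the Cameron--Martin theorem.
\end{enumerate}

\section{Decoupling of scales}\label{sec:scales}

This section provides the tool with which we combine estimates from different bands.

A geodesic $\xi\colon[a,b]\to\CS$ is \emph{$\delta$-radial} if $\big||\xi(t)|-t\big|\le\delta$ for all $t$. It is a \emph{$\delta$-arm over $[a,b]$} if in addition $h(\xi(t))\ge t-\delta$ for all $t$. Let $A_\delta(a,b)$ be the event that there are five pairwise disjoint $\delta$-arms over $[a,b]$. A $0$-arm is part of a geodesic from $x$ to $\partial H_b$. By (F3), we thus have up to a null set
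\begin{equation}\label{eq:A0}
A_0(a,b)=\{|y|>b\text{ and at least five trees of }\CF_b\text{ have }W_*<a\}.
\end{equation}

\begin{lemma}\label{lem:moments}
If $r\le s/2$ and $u=z/s^2$, then
\[ \HH_{s,z}\big[e^{9U_r/8}\big]\le8e^{5u/6},\qquad \HH_{s,z}\big[e^{9U_r/8}\,\one_{A_0(r,s)}\big]\le C(r/s)^4e^{u}. \]
\end{lemma}

\begin{proof}
For a single tree, put $\Phi=e^{9Z_r/(8r^2)}$. We combine \eqref{eq:density} with \eqref{eq:laplace} for $a=r$ and $a=2r$, and with its derivative in $a$. This gives
\begin{gather*}
\N_s[\Phi-1;W_*>0]=\tfrac32\big(s^{-2}-(s+r)^{-2}\big)\le\tfrac56s^{-2},\qquad
\N_s[\Phi\mid W_*=0]=\Big(\frac{2s}{s+r}\Big)^3\le8,\\
\N_s[\Phi;0<W_*<r]=\tfrac32\big((s-r)^{-2}-(s+r)^{-2}\big)\le Crs^{-3}.
\end{gather*}
The length $Z_r$ is additive over the trees, so the first bound follows from the exponential formula for Poisson processes. On $A_0(r,s)$, four of the Poisson trees have $W_*<r$. By the Mecke formula, the second quantity is at most $(Cur/s)^4\cdot8e^{5u/6}$.
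\end{proof}

In what follows, $a<b$ are integer powers of $2$; we call such numbers \emph{dyadic}. For a $\CG_{a/2}$-measurable variable $X$ with values in $[0,1]$, let $\|X\|_{[a,b]}$ be the smallest constant such that
\[ \mu\big[Xe^{U_{a/2}}\mid\CG_{4b}\big]\le\|X\|_{[a,b]}\,e^{U_{4b}}\quad\text{on }\{|y|>4b\}. \]
We identify events with their indicators, and omit the interval when it is clear. This norm is invariant under scaling.

We say that $X$ \emph{lives on $[a,b]$} if it is a rotation invariant function of $\CF_{2b}$ truncated at $a/2$. Any path of length at most $b-a$ between the ends of a $\delta$-arm over $[a,b]$ stays in $\{a-\delta\le h\le b+\delta\}$, because $h$ is $1$-Lipschitz. By (F4), events concerning $\delta$-arms over $[a,b]$ therefore live on $[a,b]$ when $\delta\le a/8$.

\begin{lemma}\label{lem:norm}
The following hold with absolute constants.
\begin{enumerate}[(i)]
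\item If $[a_i,b_i]\subseteq[a,b]$ for $1\le i\le n$ and $8b_{i+1}\le a_i$ for $i<n$, then $\|\prod_iX_i\|_{[a,b]}\le8^{n+1}\prod_i\|X_i\|_{[a_i,b_i]}$. Moreover, $\mu[X;|y|>4b]\le Cb^{-2}\|X\|_{[a,b]}$.
\item If $X$ lives on $[a,b]$, then $\|X\|\le C(b^2\mu[X])^{1/9}$.
\item We have $\|A_0(a,b)\|\le C(a/b)^4$. If $X\le\one_{A_0(a,b)}$ lives on $[a,b]$, then
\[ \|X\|\le C(a/b)^{32/9}(b^2\mu[X])^{1/9}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), condition successively from the outside inwards. By Lemma~\ref{lem:moments}, each gap costs at most a factor $8$. The last assertion of (i) follows from the density in (F1). The first assertion of (iii) follows from Lemma~\ref{lem:moments} in the same way.

For the remaining bounds, rescale so that $4b=1$, and let $X$ live on $[a,b]$. Let $z\le z'\le z+1$. We can obtain $\HH_{1,z'}$ from $\HH_{1,z}$ by inserting, next to the special tree, an arc of length $z'-z$ with independent Poisson trees. By \eqref{eq:min}, with probability at least $e^{-6}$ none of these reaches level $1/2$, and then $X$ is unchanged. Thus $\HH_{1,z}[X]\le e^6\HH_{1,z'}[X]$. Integrating over $z'$ against the density in (F1), we get
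\[ \HH_{1,z}[X]\le Ce^{2z}\mu[X]. \]
By H\"older's inequality,
\[ \HH_{1,z}\big[Xe^{U_{a/2}}\big]\le\HH_{1,z}[X]^{1/9}\,\HH_{1,z}\big[Xe^{9U_{a/2}/8}\big]^{8/9}. \]
The last expectation is at most $8e^{5z/6}$. If $X\le\one_{A_0(a,b)}$, it is at most $C(a/b)^4e^{5z/6}$, by Lemma~\ref{lem:moments} applied between the successive levels $a/2,a,b,4b$. Since $\frac29+\frac89\cdot\frac56<1$, both bounds follow.
\end{proof}

\section{Strong confluence at the optimal rate}\label{sec:confluence}

In this section we prove Theorem~\ref{thm:confluence}. The upper bound comes from the following estimate, which we will use again in Section~\ref{sec:arms}.

\begin{proposition}\label{prop:meet}
There is a constant $C_0$ such that, with $L=C_0\eps\log\eps^{-1}$, the following holds on $\{\eps\le\sigma\le\eps^{-1}\}$ off an event of measure $O(\eps)$. Any two geodesics $\eta_1,\eta_2\colon[0,L]\to\CS$ with $\sup_td(\eta_1(t),\eta_2(t))\le\eps$ intersect.
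\end{proposition}

\subsection{Almost radial geodesics follow geodesics from the root}

\begin{lemma}\label{lem:thin}
Fix $R>1$. Off an event of measure $O(\delta^{1/5})$, every point $w$ with
\[ |w|+d(w,y)\le|y|+\delta\quad\text{and}\quad\tfrac12\le|w|\le\min(R,|y|-\tfrac14) \]
satisfies $d(w,\gamma(|w|))\le5\delta^{1/5}$.
\end{lemma}

\begin{proof}
Let $\alpha=\delta^{1/5}$ and $\beta=\delta^{1/2}$. Consider the $O(1/\alpha)$ multiples $r$ of $\alpha$ in $[1/2,R+1]$. If $r<|y|$, the point $\gamma(r)$ is $\CG_r$-measurable and $0$-optimal. By (M3) with $k=1$ and by \eqref{eq:arc}, all $\delta$-optimal points of $\partial H_r$ lie within distance $2\alpha$ of $\gamma(r)$, off an event of measure $O(\delta^{1/2+o(1)})$. The union over $r$ of these events has measure $O(\delta^{1/5})$.

Given $w$, choose $r$ with $|w|\le r<|w|+\alpha$. Let $q$ be the first point of $H_r$ on a geodesic from $y$ to $w$. Then
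\[ d_r(y,q)+r\le d(y,q)+d(q,w)+|w|\le|y|+\delta, \]
so $q$ is $\delta$-optimal. Also $d(q,w)=d(y,w)-d(y,q)\le\alpha+\delta$. Hence $d(w,\gamma(|w|))\le(\alpha+\delta)+2\alpha+\alpha$.
\end{proof}

The error in Lemma~\ref{lem:thin} is too large for a union bound over a $\delta$-net. We can make it as small as we like if we only ask that some geodesic from $x$ be followed in one of several bands.

\begin{lemma}\label{lem:shadow}
For each $P\ge1$ there is a dyadic $R$ such that the following holds off an event of measure $O(\delta^P)$. Let $\xi\colon[1,R]\to\CS$ be a $\delta$-radial geodesic with $d(\xi(R),y)\le\delta$. Then there are $r\in[16,R/16]$ and a geodesic $\gamma'\colon[0,r]\to\CS$ from $x$ such that
\[ d(\xi(t),\gamma'(t))\le\delta^{1/40}\quad\text{for all }t\in[r/2,3r/4]. \]
\end{lemma}

\begin{proof}
Let $M=\lceil270P\rceil$ and $R=16^{M+1}$. We consider the levels $r=16^j$ for $1\le j\le M$. If $\xi$ exists, then $|y|\ge R-2\delta$ and $h(\xi(t))\ge t-2\delta$ for all $t$.

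\emph{Step 1. There are few places where $\xi$ can cross $\partial H_r$.} The path $\xi$ meets $\partial H_r$ only at times in $[r-\delta,r+2\delta]$. Let $q'$ and $q$ be its positions at the smallest and at the largest such time. Then $d_r(y,q)\le R-r+2\delta\le|y|-r+4\delta$, and $d(q,q')\le3\delta$. By (M4), off an event of measure $O(\delta^P)$, the point $q'$ is $2\delta^{2/3}$-optimal.

Apply (M3) with $\beta=\delta^{1/3}$ and $k$ large in terms of $P$. Off another event of measure $O(\delta^P)$, the $2\delta^{2/3}$-optimal points are covered by $k$ arcs of length $2\beta^2$. Their centers $p_1,\ldots,p_k$ can be chosen $\CG_r$-measurably. On the exceptional event we set $p_i=\gamma(r)$.

\emph{Step 2. Each place is unlikely to be bad.} For $p\in\partial H_r$, let $\gamma_p$ be the simple geodesic from $p$, parametrized by the distance to $x$. Call $p$ \emph{bad} if there is a $1$-Lipschitz path $\zeta\colon[r/2,t_0]\to\CS$ such that
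\begin{itemize}
\item $\zeta(t_0)$ lies in the arc of length $2\beta^2$ centered at $p$, and $h(\zeta(t))<r$ for $t<t_0$;
\item $t-2\delta\le h(\zeta(t))\le|\zeta(t)|\le t+\delta$ for all $t$;
\item $d(\zeta(t),\gamma_p(t))>\delta^{1/40}$ for some $t\in[r/2,3r/4]$.
\end{itemize}
By (F4), this property is determined by $\CF_r$ truncated at $r/4$. So the proportion $\tau_r$ of bad points, with respect to boundary length, lives on $[r/2,r]$.

By the rotation invariance in (F1), $\mu[\tau_r]$ is the measure of the event that $\gamma(r)$ is bad. By \eqref{eq:arc}, the arc around $\gamma(r)$ has diameter at most $2\delta^{1/6}$ off an event of measure $O(\delta^{1/3})$. In that case a path with the first two properties satisfies $|\zeta(t)|+d(\zeta(t),y)\le|y|+3\delta^{1/6}$. Lemma~\ref{lem:thin} then excludes the third property off an event of measure $O(\delta^{1/30})$. Thus $\mu[\tau_r]=O(\delta^{1/30})$, and Lemma~\ref{lem:norm}(ii) gives $\|\tau_r\|=O(\delta^{1/270})$.

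\emph{Step 3. Conclusion.} Let $E_r$ be the event that one of $p_1,\ldots,p_k$ is bad. It is $\CG_{r/4}$-measurable. Conditioning on $\CG_r$ and using rotation invariance again, we obtain $\|E_r\|_{[r/2,r]}\le k\|\tau_r\|$. By Lemma~\ref{lem:norm}(i), the event that $|y|>R/4$ and all $M$ events $E_r$ occur has measure $O(\delta^P)$. If some $E_r$ fails, then Step 1, applied to the part of $\xi$ before $q'$, shows that we can take $\gamma'=\gamma_{p_i}$ for some $i$.
\end{proof}

\subsection{Points which nearby geodesics must visit}

\begin{lemma}\label{lem:gate}
For each $P\ge1$ there is $C_1$ such that the following holds off an event of measure $O(\eps^P)$. For every interval $J\subseteq[0,|y|]$ of length at least $C_1\eps\log\eps^{-1}$, there is a point which lies on every geodesic $\eta\colon J\to\CS$ with $\sup_Jd(\eta(t),\gamma(t))\le\eps$.
\end{lemma}

\begin{proof}
We perform the reverse exploration (F2) in steps of width $w=\eps/\theta$, where the constant $\theta$ is chosen below. Step $k\ge1$ covers the levels $J_k=[|y|-(k+1)w,|y|-kw]$. Say that it is \emph{open} if $|y|>(k+1)w$ and some geodesic $\eta\colon J_k\to\CS$ with $\sup d(\eta(t),\gamma(t))\le\eps$ avoids the midpoint $m$ of $\gamma(J_k)$. We claim that, given the earlier steps, with probability at least $p>0$ an event determined by the exploration up to the end of step $k$ prevents this step from being open.

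Rescale so that $w=1$. If the current boundary length is at most $2$, then by \eqref{eq:min} the exploration ends during this step with probability at least $e^{-3}$. Otherwise, consider the slice over the arc of length $2$ centered at the position of $\gamma$, truncated at depth $1$. Its law does not depend on the past. With positive probability, both halves of the arc carry a tree of depth larger than $1$. By (F3), $m=\gamma(t)$ is then an interior point of the slice, at distance more than $4a$ from its boundary for some $a>0$. By (M2), there is $\theta\in(0,a/2)$ such that every geodesic whose ends are within $\theta$ of $\gamma(t-a)$ and $\gamma(t+a)$ visits $m$. For given $a$ and $\theta$, these properties are determined by the slice. We fix deterministic values for which they have positive probability. This proves the claim.

By \eqref{eq:min}, the event that some $n$ consecutive steps are all open has measure at most
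\[ \sum_{k\ge1}\tfrac32(kw)^{-2}(1-p)^n\le C\eps^{-2}(1-p)^n. \]
We take $n$ to be a large multiple of $\log\eps^{-1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:confluence}}

\begin{proof}[Proof of Proposition~\ref{prop:meet}]
Take $R$ from Lemma~\ref{lem:shadow} with $P=31$, and $C_1$ from Lemma~\ref{lem:gate} with $P=29$. Let $\lambda=C_1\eps\log\eps^{-1}$ and $L=R\lambda$. For each ordered pair of distinct indices $i,j\le\eps^{-14}+1$, let $(z_i,z_j)$ play the role of $(x,y)$. Apply Lemma~\ref{lem:net} with $\delta=\eps^2$, Lemma~\ref{lem:shadow} to the metric $d/\lambda$ with $\delta=\eps$, and Lemma~\ref{lem:gate} with $2\eps$. The exceptional events have total measure $O(\eps^{-28}(\lambda^{-2}\eps^{31}+\eps^{29}))=O(\eps)$.

Off these events, choose $z_i$ and $z_j$ within $\eps^2$ of $\eta_1(0)$ and $\eta_1(L)$. Lemma~\ref{lem:shadow} gives a geodesic $\gamma'$ from $z_i$, of length $r\lambda$, such that $d(\eta_1(t),\gamma'(t))\le\lambda\eps^{1/40}\le\eps$ on $J=[r\lambda/2,3r\lambda/4]$. By Lemma~\ref{lem:net}, $\gamma'(J)$ lies on the geodesic from $z_i$ to another of our points. The interval $J$ has length at least $4\lambda$, and both $\eta_1$ and $\eta_2$ stay within $2\eps$ of $\gamma'$ on $J$. By Lemma~\ref{lem:gate}, they have a common point.
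\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:confluence}(i)]
By the Borel--Cantelli lemma, the conclusion of Proposition~\ref{prop:meet} holds a.e.\ for all small dyadic values of the parameter. Let $\eta_1,\eta_2$ be as in the statement. After possibly reversing $\eta_2$, the triangle inequality gives $|T_1-T_2|\le2\eps$ and $d(\eta_1(0),\eta_2(0))\le5\eps$ \cite[Lemma~3.8]{MQ}. It follows that $d(\eta_1(t),\eta_2(t))\le7\eps$ for $t\le T=\min(T_1,T_2)$.

Apply the proposition with the dyadic parameter in $[7\eps,14\eps)$, on the intervals $[\eps,\eps+L]$ and $[T-\eps-L,T-\eps]$. The geodesics meet in both intervals. By (M1), they coincide between the two meeting points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:confluence}(ii)]
Consider the slice over a Poisson forest on an arc of length $\ell$, explored down to depth $1$. Say that this step \emph{succeeds} if the boundary length at depth $1$ lies in $[1,B]$, and the two sides are joined by a path of length at most $B$ in the part of the slice between depths $1/2$ and $1$. If the slice survives to depth $1$, its level curve at depth $3/4$ joins the two sides, and can be approximated by a path of finite length. So for $\ell=1$ and some $B$, the step succeeds with probability $p_0>0$. For $\ell\in[1,B]$, we ask in addition that all trees outside a fixed subarc of length $1$ have depth less than $1/2$. This shows that the step succeeds with probability at least $p=e^{-6B}p_0$.

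By (F2) and scaling, a slice over an arc of length $w^2$ succeeds in $n$ consecutive steps of width $w$ with probability at least $p^n$. Take $n=\lfloor\log w/\log p\rfloor$, so that $p^n\ge w$.

Fix a rational $t>0$. On $\{|y|>t\}$, condition on the reverse exploration down to level $|y|-t$, and let $Y>0$ be the boundary length there. The circle contains $\lfloor Y/w^2\rfloor$ disjoint arcs of length $w^2$, whose slices are independent. By the Borel--Cantelli lemma, for all small dyadic $w$ one of these slices succeeds $n$ times. Since $nw\to0$, for small $w$ the complementary arc also carries a tree of depth larger than $nw$. By (F3), the two sides of the slice are disjoint geodesics of length $nw$. Their Hausdorff distance, even measured in the slice, is at most $(B+1)w$. We take the largest dyadic $w\le\eps/(B+1)$.
\end{proof}

\section{The five-arm estimate up to constants}\label{sec:arms}

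The goal of this section is to show that approximate arms are at most a constant times more likely than exact ones.

\begin{proposition}\label{prop:arms}
There is a constant $C$ such that $\|A_{a/8}(a,b)\|\le C(a/b)^4$ for all dyadic $a<b$.
\end{proposition}

From now on, $R$ is the constant of Lemma~\ref{lem:shadow} for $P=8$. We first show that almost radial geodesics are very likely to be exactly radial.

\begin{lemma}\label{lem:rigid}
There is $c>0$ such that the following hold off an event of measure $O(\delta^c)$.
\begin{enumerate}[(i)]
\item Let $t\in[2,R]$, let $\xi\colon[1,t]\to\CS$ be a $\delta$-radial geodesic, and let $\gamma'$ be a geodesic from $x$ of length at least $t+1$. If $\xi(t)\in\gamma'$, then $\xi([2,t])\subseteq\gamma'$.
\item For every $\delta$-radial geodesic $\xi\colon[1,R]\to\CS$, the function $|\xi(t)|-t$ is constant on $[2,4]$.
\end{enumerate}
\end{lemma}

\begin{proof}
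By \eqref{eq:area}, the restrictions on $\sigma$ in Lemma~\ref{lem:net} and Proposition~\ref{prop:meet} cost only a positive power of $\delta$ below.

(i) Apply Lemma~\ref{lem:net} with $\delta^{1/100}$ in place of $\delta$. There is $i\le\delta^{-7/100}$ such that the geodesic from $x$ to $z_i$ contains $\gamma'([0,t+1/2])$. Going from $z_i$ along this geodesic to $\xi(t)$, and then along $\xi$, we see that $|\xi(s)|+d(\xi(s),z_i)\le|z_i|+2\delta$ for $s\in[1,t]$. Apply Lemma~\ref{lem:thin} to all the pairs $(x,z_i)$. Off an event of measure $O(\delta^{1/5-7/100})$, we get $d(\xi(s),\gamma'(s))\le7\delta^{1/5}$ for $s\in[1,t]$. By Proposition~\ref{prop:meet}, $\xi([1,2])$ meets $\gamma'$. Now (M1) gives the claim.

(ii) By Lemma~\ref{lem:net}, some $z_i$ with $i\le\delta^{-7}$ is within $\delta$ of $\xi(R)$. Apply Lemma~\ref{lem:shadow} to all the pairs $(x,z_i)$, at a cost $O(\delta)$. We obtain $r\ge16$ and a geodesic $\gamma'$ from $x$ of length $r$ which is $\delta^{1/40}$-close to $\xi$ on $[r/2,3r/4]$. By Proposition~\ref{prop:meet}, $\xi(t)\in\gamma'$ for some $t$ in this interval. Then (i) applies.
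\end{proof}

For dyadic $r\ge8\delta$, let $B_\delta(r)$ be the event that there is a $\delta$-arm $\xi$ over $[r,Rr]$ for which $|\xi(t)|-t$ is not constant on $[2r,4r]$. This event lives on $[r,Rr]$. By Lemmas~\ref{lem:rigid}(ii) and~\ref{lem:norm}(ii),
\begin{equation}\label{eq:break}
\|B_\delta(r)\|\le C(\delta/r)^c.
\end{equation}
Let $\xi$ be a $\delta$-arm over $[a,b]$, where $\delta\le a/8$, and suppose that $B_\delta(r)$ fails for all dyadic $r\in[a,b/R]$. Then $|\xi(t)|-t$ is constant on $[2a,4b/R]$. On this interval we have $h(\xi(t))\ge\min(|\xi(t)|,4b/R-\delta)$. So a shift of the parameter turns a part of $\xi$ into a $0$-arm over $[4a,2b/R]$. Therefore
\begin{equation}\label{eq:inclusion}
A_\delta(a,b)\subseteq A_0(4a,2b/R)\cup\bigcup_{a\le r\le b/R}B_\delta(r).
\end{equation}
Here and in the next proof, an arm event is omitted if its interval has empty interior.

\begin{proof}[Proof of Proposition~\ref{prop:arms}]
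By scaling, take $a=1$ and $\delta=1/8$. Let $f(b)=b^4\|A_\delta(1,b)\|$ for $b>1$, and let $f(b)=1$ for $b\le1$. On $A_\delta(1,b)$, either $A_0(4,2b/R)$ occurs, or there is a largest dyadic $r\in[1,b/R]$ for which $B_\delta(r)$ occurs. In the second case we apply \eqref{eq:inclusion} to $[2r,b]$, and find that the three events
\[ A_0(8Rr,2b/R),\qquad B_\delta(r),\qquad A_\delta(1,r/8) \]
all occur. Their intervals are separated as in Lemma~\ref{lem:norm}(i). By Lemma~\ref{lem:norm}(iii) and \eqref{eq:break},
\[ f(b)\le C+C\sum_{1\le r\le b/R}r^{-c}f(r/8), \]
where the sum is over dyadic $r$. Since $\sum r^{-c}<\infty$, the discrete Gronwall inequality shows that $f$ is bounded.
\end{proof}

\section{The geometry around five arms}\label{sec:cone}

In this section we show that five arms around $x$ force the presence of many other approximate $5$-stars.

Let $N\ge2$ and $s$ be dyadic. Let $\CV_N(s)$ be the set of points $u$ with $|u|\le Ns$ from which there are five geodesics such that
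\begin{itemize}
\item each ends at a point $w$ with $h(w)=|w|=2Ns$ and has length less than $2Ns+|u|-2s$;
\item they are pairwise disjoint outside the open ball $B(u,s)$.
\end{itemize}
Set $V_N(s)=s^{-4}\nu(\CV_N(s))$. A path from $u$ to such a point $w$, with length less than $2Ns+|u|-2s$, stays in $\{|\cdot|>s\}$. It therefore stays in $\CB(s,8Ns)$, and so this band determines $V_N(s)$. For $K=2^k$ and dyadic $a$, let
\[ \ol V_{N,K}(a)=\frac1k\sum_{a\le s\le Ka/(4N)}V_N(s), \]
where the sum is over dyadic $s$. Events concerning this variable live on $[a,Ka]$.

\begin{proposition}\label{prop:many}
For every $\Lambda>0$ there is $N$ such that, as $K\to\infty$,
\[ \big\|A_0(1,K)\cap\{\ol V_{N,K}(1)<\Lambda\}\big\|_{[1,K]}=o(K^{-4}). \]
\end{proposition}

\subsection{Five slit Brownian planes}

Take five independent Brownian planes, and cut each of them along its geodesic ray. Glue the five resulting infinite slices cyclically along their sides. We call this space the \emph{five-armed plane}, and denote its law by $\Q$. It has an apex $x$ and five geodesic rays $\gamma_1,\ldots,\gamma_5$ from $x$, which are disjoint except at $x$. Its forest at level $s$ is the concatenation of those of the five planes. By (F4), its bands are obtained from its forests in the same way as in the Brownian map.

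The law $\Q$ is scale invariant. Scaling by a factor $2$ is mixing, and hence ergodic. Indeed, by (P1) each plane is a function of a nine-dimensional Brownian motion and of two Poisson processes of intensity $2\,dt\otimes\N_0$. Scaling acts on each of these independent objects as a mixing transformation.

\begin{lemma}\label{lem:limit}
As $K\to\infty$ we have $\mu(A_0(1,K))\sim cK^{-6}$. Let $\Delta(K,m)$ be the total variation distance between the laws of $\CF_{K/m}$ truncated at $m$ under $\mu(\,\cdot\mid A_0(1,K))$ and under $\Q$. Then $\lim_{m\to\infty}\limsup_{K\to\infty}\Delta(K,m)=0$.
\end{lemma}

\begin{proof}
Given $U_K$, the number of non-special trees of $\CF_K$ with $W_*<1$ is Poisson with mean $(3+o(1))U_K/K$. The first assertion follows from \eqref{eq:A0} and (F1). It also follows that, given $A_0(1,K)$, the mean of $U_K$ stays bounded, and there are exactly five trees with $W_*<1$ with probability tending to $1$. The other trees which reach level $K/m$ are Poisson in number with mean $O(U_K/m)$. So with probability $1-O(1/m)$ there are none.

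Given their minima $a_i\in[0,1)$, the five trees are independent with laws $\N_K(\,\cdot\mid W_*=a_i)$. By \eqref{eq:density}, after truncation at $m$, each has density at most $(m/(m-1))^3$ with respect to the law for $a_i=0$. Replacing all the $a_i$ by $0$ thus costs $O(1/m)$ in total variation. By (P1), the five trees are now the initial parts of the trees of five Brownian planes. By scaling, the probability that one of the remaining parts reaches level $K/m$ depends only on $m$, and it tends to $0$.
\end{proof}

In the five-armed plane, define the \emph{excess}
\[ e_k(w)=\inf_{t\ge0}\big(d(\gamma_k(t),w)+|w|-t\big)\ge0. \]
The expression in parentheses is non-increasing in $t$, and $e_k$ is continuous. The next lemma says that it is expensive to change arms far from the apex.

\begin{lemma}\label{lem:excess}
Almost surely under $\Q$, we have $e_k(\gamma_j(r))\to\infty$ as $r\to\infty$ for all $j\ne k$.
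\end{lemma}

\begin{proof}
The variable $e_k(\gamma_j(r))$ is non-decreasing in $r$ and has the law of $re_k(\gamma_j(1))$. It is thus enough to show that $e_k(\gamma_j(1))>0$.

Let $E$ be an event which lives on $[1,8]$. On $A_0(1/K,K)$, the events $A_0(1/K,1/8)$ and $A_0(64,K/4)$ both occur. By Lemma~\ref{lem:limit}, scaling and Lemma~\ref{lem:norm},
\begin{equation}\label{eq:transfer}
\Q(E)=\lim_{K\to\infty}\frac{\mu(E\cap A_0(1/K,K))}{\mu(A_0(1/K,K))}\le C\|E\|\le C\mu(E)^{1/9}.
\end{equation}
Let $E_r$ be the event that there are a $2$-arm $\xi$ over $[r,4r]$ and a $0$-arm $\gamma'$ over $[r,8r]$ with $\xi(4r)=\gamma'(4r)$ and $\xi(2r)\ne\gamma'(2r)$. By scaling, Lemma~\ref{lem:rigid}(i) and \eqref{eq:transfer}, we have $\Q(E_r)=O(r^{-c})$. So there is a.s.\ a dyadic $r_1\ge16$ such that $E_r$ fails for all dyadic $r\ge r_1$.

Let $t\ge4r_1$ be dyadic. Let $\xi$ be a geodesic from $\gamma_j(1)$ to $\gamma_k(t)$, parametrized so that it ends at time $t$. Its length lies in $[t-1,t+1]$, so its restriction to $[1,t]$ is a $2$-arm. The failure of $E_r$ for $r=t/4,t/8,\ldots,r_1$ shows successively that $\xi(2r)=\gamma_k(2r)$. Letting $t\to\infty$, we obtain
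\[ e_k(\gamma_j(1))=d(\gamma_k(2r_1),\gamma_j(1))+1-2r_1. \]
If this were zero, some geodesic from $\gamma_k(2r_1)$ to $x$ would leave $\gamma_k$. This would produce a second geodesic ray from $x$ in one of the five planes, contrary to (P1).
\end{proof}

\subsection{A second star with the same arms}

Let $\rho=1/100$ and $t_0\ge3$. For a point $u$ of the five-armed plane, let $F_k(u)$ be the set of points at distance $\rho$ from $u$ which lie on a geodesic from $u$ to some $\gamma_k(t)$ with $t\ge t_0$. Call $u$ \emph{good} if $3/4<|u|<3/2$ and
\begin{enumerate}[(a)]
\item $|d(\gamma_k(t),u)-t|<|u|-3\rho$ for all $k$ and all $t\ge t_0$;
\item the sets $F_1(u),\ldots,F_5(u)$ have pairwise disjoint closures.
\end{enumerate}

\begin{lemma}\label{lem:good}
There is $t_0$ such that, with positive $\Q$-probability, the set of good points has positive area.
\end{lemma}

The Euclidean plane with five equally spaced rays has good points. We will make the space nearly Euclidean around the apex, and then lengthen paths further out so that the five rays become the only useful ways of getting there.

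\begin{proof}
Let $L$ be large and let $\eta$ be small. We write $o(1)$ for deterministic error bounds which tend to $0$ as $\eta\to0$ with $L$ fixed. Let $v_1,\ldots,v_5$ be the fifth roots of unity, in some order.

\emph{Step 1. A flat neighborhood of the apex.} We first work in a single Brownian plane, on the event in (P4) for the radius $20L$. Approximate Euclidean paths by chains of short geodesics. This shows that each $w\in B(x,15L)$ is joined to $\gamma(15L)$ by a path on which $|\cdot|\ge|w|-o(1)$. Hence $h\ge\min(|\cdot|,15L)-o(1)$ everywhere. The images under $\psi$ of geodesics from $x$ are within $o(1)$ of radii. In particular, $\psi(\partial H_{10L})$ is $o(1)$-dense in the circle of radius $10L$.

Sample five independent uniform points of $\partial H_{10L}$. With positive probability, their images are within $o(1)$ of the points $10Lv_k$. Their geodesics to $x$ are then disjoint down to a deterministic level $r_0=o(1)$. By (F3), each of the five arcs between them carries a tree which reaches level $r_0$.

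Consider the five forests on these arcs, truncated at $r_0$. Their lengths have a joint density. Given the lengths, their law is absolutely continuous with respect to that of five independent truncated Poisson forests of intensity $dt\otimes\N_{10L}$, by \eqref{eq:density}. Under $\Q$, the five forests between the rays $\gamma_k$ have lengths with a positive density, by (P2). By \eqref{eq:density}, their density with respect to the same Poisson law is positive whenever all five reach level $r_0$. The configurations of the band $\CB(r_0,10L)$ just described, with the $\gamma_k$ as the five marked geodesics, therefore have positive $\Q$-probability.

Let $X=\{r_0<h\le4L\}$. In either space, a geodesic between $w,w'\in X$ is too short to reach level $10L$. If it reaches level $r_0$, its length is within $2r_0$ of $|w|+|w'|$. The band thus determines distances on $X$ up to $2r_0$. We conclude that, with positive $\Q$-probability, there is a map $\psi$ on $X$ whose image is $o(1)$-dense in the disk of radius $4L$, and which satisfies
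\begin{equation}\label{eq:flat}
\begin{gathered}
|\psi(w)-\psi(w')|=d(w,w')+o(1),\qquad |\psi(w)|=|w|+o(1)=h(w)+o(1),\\
\psi(\gamma_k(t))=tv_k+o(1)\quad\text{for }1\le t\le L.
\end{gathered}
\end{equation}
By Lemma~\ref{lem:excess}, we can fix $t_0>L$ such that, with positive probability, we also have
\begin{equation}\label{eq:far}
e_k(\gamma_j(t_0))>4\quad\text{for all }j\ne k.
\end{equation}
We work on this event from now on.

\emph{Step 2. Lengthening paths between the rays.} Let $O=\{L<|\cdot|<t_0\}\setminus\bigcup_k\gamma_k$. Using (P5) in each of the five planes, choose functions $\phi^{(n)}\ge0$ which are supported in $O$ and tend to infinity locally uniformly on $O$. Let $d^{(n)}$ be the metric obtained by multiplying lengths by $e^{\phi^{(n)}}$. The rays $\gamma_k$ remain geodesic, both in the individual planes and after gluing.

We claim that for large $n$, every $d^{(n)}$-geodesic from a point $\gamma_k(t)$ with $t\ge t_0$ to a point $w$ with $|w|\le2$ passes within $d$-distance $\eta$ of $\gamma_k(L)$. Such a geodesic has $d^{(n)}$-length at most $t+2$, since one can go through $x$. Hence $e_k\le4$ along it. It also contains a path from $\{|\cdot|=t_0\}$ to $\{|\cdot|=L\}$ of $d^{(n)}$-length at most $t_0-L+4$.

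Suppose that the claim fails for some $k$ and infinitely many $n$. By the Arzel\`a--Ascoli theorem, a subsequence of the corresponding paths converges uniformly to a path $\pi$ which avoids $\gamma_k(L)$. The path $\pi$ does not visit $O$, because the $d^{(n)}$-lengths are bounded. It therefore crosses $\{L<|\cdot|<t_0\}$ along a single ray $\gamma_j$, and contains $\gamma_j(t_0)$ and $\gamma_j(L)$. Since $e_k\le4$ on $\pi$, \eqref{eq:far} forces $j=k$. This contradiction proves the claim. Fix such an $n$ and write $\wt d=d^{(n)}$.

\emph{Step 3. Good points for $\wt d$.} Let $w\in X$ with $|w|\le2$, and let $t\ge t_0$. A $d$-geodesic from $\gamma_k(L/2)$ to $w$ stays in $\{|\cdot|<L\}$, where lengths have not changed. Together with Step 2, this gives
\[ t-L+d(\gamma_k(L),w)-2\eta\le\wt d(\gamma_k(t),w)\le t-L/2+d(\gamma_k(L/2),w). \]
By \eqref{eq:flat}, it follows that
\begin{equation}\label{eq:linear}
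\wt d(\gamma_k(t),w)=t-\langle\psi(w),v_k\rangle+O(1/L)+o(1).
\end{equation}
Note also that $\wt d=d$ on $\{|\cdot|\le2\}$.

There is a small ball of points $u$ with $\psi(u)=e^{i\pi/10}+o(1)$. Since $|\langle e^{i\pi/10},v_k\rangle|\le\cos(\pi/10)<0.96$, these points satisfy (a) for $\wt d$. If $w\in F_k(u)$ for $\wt d$, then \eqref{eq:flat} and \eqref{eq:linear} give
\[ |\psi(w)-\psi(u)|=\rho+o(1),\qquad\langle\psi(w)-\psi(u),v_k\rangle=\rho+O(1/L)+o(1). \]
If we take $L$ large and then $\eta$ small, $\psi(w)$ is within $\rho/10$ of $\psi(u)+\rho v_k$. So (b) holds as well.

There are only countably many choices for the five functions which make up $\phi^{(n)}$. For one fixed choice, the five modified planes thus have good points of positive area with positive probability. The lemma follows from the absolute continuity in (P5).
\end{proof}

\begin{lemma}\label{lem:log}
We have $\Q[V_N(1)]\ge c\log N$ for all large $N$.
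\end{lemma}

\begin{proof}
Let $u$ be a point of the first plane $\CP$. Let $H$ be the filled ball of radius $\rho$ around $u$ in $\CP$, and let $D=\CP\setminus H$, with internal metric $d_D$.

\emph{Step 1. Being good does not depend on the inside of $H$.} Consider the condition
\begin{equation}\label{eq:robust}
d_\CP(\gamma(t),u)+d_\CP(u,x)>t+2\rho\quad\text{for all }t\ge0.
\end{equation}
It implies that $\gamma$ avoids the closed ball of radius $\rho$ around $u$, and hence avoids $H$. It is equivalent to the existence of a $d_D$-geodesic ray $\gamma'$ from $x$ in $D$ with $d_D(\gamma'(t),\partial D)+d_D(\partial D,x)>t$ for all $t$. Indeed, such a ray is a $d_\CP$-geodesic ray, and so equals $\gamma$. Thus $(D,x)$ determines whether \eqref{eq:robust} holds, and if it does, $(D,x)$ also determines $\gamma$.

In that case, $(D,x)$ and the other four planes determine the complement of $H$ in the five-armed plane. The geodesics from a point $w\notin H$ to $u$ are exactly the shortest paths from $w$ to $\partial H$, followed by geodesics of length $\rho$ inside $H$. The value of $|u|$, the distances in (a) and the sets $F_k(u)\subseteq\partial H$ are therefore determined too.

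Finally, good points satisfy \eqref{eq:robust}. A geodesic of $\CP$ from $u$ to $\gamma(t)$ can be chosen to follow $\gamma$ after first hitting it, and it then lifts to the five-armed plane. So (a) gives \eqref{eq:robust} for $t\ge t_0$, and hence for all $t$ by monotonicity.

\emph{Step 2. Resampling $H$.} For good $u$, let $\beta(u)\in(0,1]$ be the minimum of $1$ and of the boundary length distances between the sets $F_k(u)$. Fix $t\ge t_0$ and $\eps\le\rho/2$. For each $k$, choose a shortest path from $\gamma_k(t)$ to $\partial H$, measurably in terms of the data of Step 1. These five paths are disjoint. If two of them met, we could exchange their final parts and find a point common to two of the sets $F_k(u)$.

By (P3), when we integrate over $u$ with respect to $\nu$ we may treat $u$ as the root of $\CP$, and $x$ as a point of $D$ integrated with respect to $\nu$. By (P2), the forest of $H$ then has conditional law $\HH_{\rho,z}$ given the data of Step 1, where $z$ is the length of $\partial H$. The five paths cut $\partial H$ into arcs of length at least $\beta(u)$. One arc carries the special tree. By \eqref{eq:min}, each of the other four independently carries a tree with $W_*<\eps$ with probability at least $c\beta(u)\eps$. If they all do, then by (F3) the five paths extend to geodesics to $u$ which are disjoint outside $B(u,\eps)$. The mean area of the good points with such geodesics is thus at least
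\[ c\eps^4\,\Q\Big[\int_\CP\one_{\{u\text{ is good}\}}\,\beta(u)^4\,\nu(du)\Big]\ge c_1\eps^4. \]
By Lemma~\ref{lem:good} and the symmetry between the planes, we can take $c_1>0$. It does not depend on $t$ or $\eps$.

\emph{Step 3. Summing over scales.} Let $r$ be dyadic with $2/\rho\le r\le2N/t_0$. Apply Step 2 with $\eps=1/r$ and $t=2N/r$, and multiply distances by $r$. By (a), the points found in Step 2 become points of $\CV_N(1)$ with $3r/4<|u|<3r/2$. Their mean area is at least $r^4c_1\eps^4=c_1$. These sets are disjoint for different $r$, and we sum over $r$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:many}}

By Lemma~\ref{lem:log}, we can choose $N$ with $\Q[V_N(1)]\ge2\Lambda$. Fix a dyadic $m$, and keep in $\ol V_{N,K}(1)$ only the terms with $m\le s\le K/(8Nm)$. The resulting variable is determined by $\CF_{K/m}$ truncated at $m$. By the ergodic theorem, the $\Q$-probability that it is less than $\Lambda$ tends to $0$ as $K\to\infty$. We apply Lemma~\ref{lem:limit}, letting first $K$ and then $m$ tend to infinity. This gives
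\[ \mu\big(A_0(1,K)\cap\{\ol V_{N,K}(1)<\Lambda\}\big)=o(K^{-6}). \]
By Lemma~\ref{lem:norm}(iii), the norm of this event is at most $CK^{-32/9}\,o(K^{-4/9})=o(K^{-4})$. \qed

\section{Completion of the proof of Theorem~\ref{thm:stars}}\label{sec:end}

We keep $y$ fixed and let the root vary. We write $h_z$ for the function $h$ with $z$ in place of $x$, and say that an event holds \emph{at $z$} if it holds with $z$ in place of $x$.

Let $\CE$ be the event that there are a point $z$ and geodesics $\eta_1,\ldots,\eta_5\colon[0,8]\to\CS$ from $z$, disjoint except at $z$, with $h_z(\eta_i(t))=t$ for all $i$ and $t$. It suffices to show that $\mu(\CE)=0$. Indeed, a $5$-star $z$ differs from $y$, and $\CS\setminus\{z\}$ is path connected. So $h_z$ is positive at the ends of the arms, and hence $h_z(\eta_i(t))=t$ for all small $t$. Thus $\CE$ occurs once distances are multiplied by a large power of $2$.

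On $\CE$ we have $d(z,y)\ge8$, and
\begin{equation}\label{eq:near}
\text{the event $A_\delta(a,b)$ holds at every $u$ with $d(u,z)\le\delta$, for all $0<a<b\le1$.}
\end{equation}
Fix $\Lambda>0$ and take $N$ from Proposition~\ref{prop:many}.

\emph{Step 1. The first moment.} For dyadic $s\le1/(32N)$, let $G(s)$ be the set of points $u$ with $d(u,y)>4$ at which both $A_0(s,Ns)$ and $A_{2Ns}(16Ns,1)$ hold. By resampling the root, Lemma~\ref{lem:norm} and Proposition~\ref{prop:arms},
\begin{equation}\label{eq:first}
\mu\big[\sigma^{-1}\nu(G(s))\big]\le CN^{-4}(16Ns)^4=C_*s^4.
\end{equation}
The constant $C_*$ does not depend on $N$ or $\Lambda$.

\emph{Step 2. Five arms are rarely accompanied by many poor bands.} Let $\theta\in(0,1)$ be a constant to be chosen. For $K=2^k\ge32R$ and $\delta_0\le1/32$, set $a_l=(32RK)^{-l}$ and
\[ E_l=A_{\delta_0a_l}(a_l/4,RKa_l),\qquad l\ge1. \]
Call $l$ \emph{poor} if $\ol V_{N,K}(a_l)<\Lambda$. By \eqref{eq:inclusion} and \eqref{eq:break}, the event $E_l$ is contained in the union of $A_0(a_l,Ka_l)$ and an event of norm at most $C\delta_0^c$. We choose first $K$ large, using Proposition~\ref{prop:many}, and then $\delta_0$ small. With norms taken on $[a_l/4,RKa_l]$, we obtain
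\[ \|E_l\|\le CK^{-4},\qquad\|E_l\cap\{l\text{ is poor}\}\|\le\theta K^{-4}, \]
where $C$ is an absolute constant.

Let $D_n$ be the event that $|y|>4$, that $E_1,\ldots,E_n$ all occur, and that at least half of the indices $l\le n$ are poor. The intervals $[a_l/4,RKa_l]$ are separated as in Lemma~\ref{lem:norm}(i). Summing over the possible sets of poor indices, we get
\[ \mu(D_n)\le C(C'\theta^{1/2})^nK^{-4n}, \]
where $C'$ is absolute. We fix $\theta$ so that $C'\theta^{1/2}(32R)^4\le1/2$. Then $\mu(D_n)\le C2^{-n}a_n^4$.

By resampling the root, the sum over $n$ of $(3/2)^na_n^{-4}\sigma^{-1}\nu(u:D_n\text{ holds at }u)$ has finite integral. So a.e., for all large $n$, the points at which $D_n$ holds have area at most $(2/3)^na_n^4$. Note that $(2/3)^n$ is a positive power of $a_n$. By (M5), for all large $n$, every ball of radius $\delta_0a_n$ therefore contains a point at which $D_n$ fails.

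\emph{Step 3. A star creates a large area of approximate stars.} Suppose that $\CE$ occurs and that $n$ is large. Choose $x_n\in B(z,\delta_0a_n)$ at which $D_n$ fails. By \eqref{eq:near}, the events $E_1,\ldots,E_n$ hold at $x_n$, and $d(x_n,y)>4$. Hence, at $x_n$, we have $\ol V_{N,K}(a_l)\ge\Lambda$ for at least half of the indices $l\le n$.

Let $s\in[a_n,1/(32N)]$ be dyadic, and let $u$ belong to the set $\CV_N(s)$ defined with root $x_n$. We check that $u\in G(s)$. The five geodesics from $u$ end at points where $h_u\ge2Ns-d(u,x_n)\ge Ns$. Their restrictions to $[s,Ns]$ are thus disjoint $0$-arms for the root $u$. Also $d(u,z)\le Ns+\delta_0a_n\le2Ns$. So $d(u,y)>4$, and $A_{2Ns}(16Ns,1)$ holds at $u$ by \eqref{eq:near}.

The sums which define $\ol V_{N,K}(a_l)$ for different $l$ involve disjoint sets of scales. It follows that on $\CE$, for all large $n$,
\[ M_n:=\frac1{kn}\sum_{a_n\le s\le1/(32N)}s^{-4}\nu(G(s))\ge\frac\Lambda2. \]

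\emph{Step 4. Conclusion.} The sum which defines $M_n$ has at most $n\log_2(32RK)\le2kn$ terms. By Fatou's lemma and \eqref{eq:first},
\[ \frac\Lambda2\,\mu\big[\sigma^{-1}\one_\CE\big]\le\liminf_{n\to\infty}\mu\big[\sigma^{-1}M_n\big]\le2C_*. \]
Since $\Lambda$ is arbitrary and $C_*$ does not depend on it, we conclude that $\mu(\CE)=0$. \qed

\end{document}
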